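\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\dist}{\operatorname{dist}}

\title{Classification of Embedded Flat Tori in the 3-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every flat torus immersed in the round sphere $S^3$ is generated by a pair of closed wave fronts in $S^2$. We determine which pairs generate embedded tori. One of the two fronts must belong to an explicit class extending the convex curves, and two particular equidistants of the other must be simple. It follows that any embedded flat torus can be deformed to the Clifford torus through embedded flat tori. This also proves Arnold's connectedness conjecture on hyperbolic surfaces in $\R P^3$ for flat surfaces.
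\end{abstract}

\section{Introduction}

The subject of this article is the global theory of flat surfaces in $S^3$, which goes back to L.~Bianchi~\cite{Bi}. Its tools come from the geometry and topology of wave fronts.

The problem of classifying flat tori in $S^3$ was posed by S.-T.~Yau~\cite{Ya}. For \emph{immersed} tori it was solved by Y.~Kitagawa~\cite{Ki88} and J.~Weiner~\cite{We}: any such torus is built from two closed spherical curves. The \emph{embedded} ones were studied by Kitagawa~\cite{Ki95}, who proved that they are centrally symmetric, and by J.~Dadok and J.-P.~Sha~\cite{DS}. To our knowledge, it has remained unknown which pairs of curves give embedded tori, and whether these tori form a connected space.

We answer both questions. The criterion requires a check of only two spherical curves for self-intersections, and the space of embedded flat tori is connected.

The necessity of the criterion is deduced from the constancy of a certain linking number, and its sufficiency from a conformal contraction of one of the curves.

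\subsection{Spherical fronts and their equidistants (see \cite{Ar95})}

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$ and put $u(r)=e_1\cos r+e_2\sin r$. For $w\in\R^3$ denote by $\hat w$ the operator of vector multiplication by $w$. All distances and discs in $S^2$ are spherical, and smooth means $C^\infty$.

A \emph{front} is a smooth closed curve $A\colon S^1\to\SO(3)$ such that
\begin{equation}\label{front}
A(s)^{-1}A'(s)=\lambda(s)\,\hat u(\rho(s)),\qquad \lambda(s)\neq0.
\end{equation}
It should be imagined as the spherical curve $Ae_1$, possibly with cusps, co-oriented by the unit normal $Ae_2$. Put
\[
\tau=Ae_3,\qquad \gamma^r=A\,u(r).
\]
The curve $\gamma^r$ is the \emph{equidistant of level} $r$. By \eqref{front}, $\tau'\neq0$ and
\begin{equation}\label{der}
(\gamma^r)'=\lambda\sin(r-\rho)\,\tau .
\end{equation}
Thus $\rho(s)$ is the radius of curvature, and $\gamma^{\rho(s)}(s)$ is the centre of curvature. Since $\gamma^{r+\pi}=-\gamma^r$, we often regard levels and radii as points of the circle $\T=\R/\pi{\mathbb Z}$. A front defines three subsets of $\T$:
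\begin{itemize}\itemsep=0pt
\item the set $I$ of values of $\rho$;
\item the set $J$ of levels $r\notin I$ for which the regular curve $\gamma^r$ is \emph{simple}, i.e., injective on $S^1$;
\item the set $C$ of levels $r$ for which $\gamma^r(s)=\gamma^r(s')$ and $\tau(s)=-\tau(s')$ for some $s,s'$.
\end{itemize}
The set $J$ is open and disjoint from $C$. The elements of $C$ are the half-lengths of those double normals of the front whose ends are co-oriented towards each other.

Multiplying $A$ on the right by a constant rotation which preserves the axis $\R e_3$, we can shift the scale of levels or reverse it.

\subsection{Flat tori and admissible pairs}

The objects associated with a front $A_i$ will carry the subscript $i$. A pair $(A_1,A_2)$ is \emph{admissible} if $I_1\cap I_2=\varnothing$. Then $I_1$ and $I_2$ are closed arcs, possibly points. The map
\[
\Phi\colon S^1\times S^1\to\SO(3),\qquad \Phi(s,t)=A_1(s)A_2(t)^{-1},
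\]
has the differential
\begin{equation}\label{dphi}
d\Phi=A_1\big(\lambda_1\hat u(\rho_1)\,ds-\lambda_2\hat u(\rho_2)\,dt\big)A_2^{-1}.
\end{equation}
Hence it is an immersion with the normal field $A_1\hat e_3A_2^{-1}$. The induced metric is flat, because the form in parentheses is closed. The map $\Phi$ does not change if the levels of both fronts are shifted simultaneously.

We identify $\SO(3)$ with $\R P^3=S^3/\{\pm1\}$ and use the following known facts.

\begin{Theorem}[see \cite{Ki88,Ki95}]\label{kit}\quad
\begin{enumerate}\itemsep=0pt
\item For any flat torus immersed in $S^3$, the induced map of its universal covering to $\SO(3)$ has, in suitable coordinates $(s,t)\in\R^2$, the form $A_1(s)A_2(t)^{-1}$ for an admissible pair of closed fronts.
\item Any flat torus embedded in $S^3$ is invariant under the antipodal map.
\end{enumerate}
\end{Theorem}

\begin{Example}[see \cite{Pi}]\label{hopf}
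Let $A_2$ be a \emph{point front}: $\gamma_2^0$ is a constant point $O$, around which the frame makes one turn. Then $I_2=\{0\}$, so the pair is admissible whenever $\gamma_1^0$ is regular. The torus consists of all rotations taking $O$ to points of $\gamma_1^0$, and its preimage in $S^3$ is called a \emph{Hopf torus}. The map $\Phi$ is an embedding exactly when $\gamma^0_1$ is simple. A great circle gives a Clifford torus.
\end{Example}

\subsection{Hyperbolic surfaces}

A surface in $\R P^3$ is \emph{hyperbolic} if its second fundamental form is everywhere non-degenerate and indefinite. V.I.~Arnold~\cite{Ar88} stated several conjectures on closed embedded hyperbolic surfaces; see \cite{KN} for progress on the one concerning lines in their complements. Another of them says that every such surface can be deformed to a quadric through embedded hyperbolic surfaces.

By the Gauss equation, the product of the principal curvatures of a flat surface is $-1$. So flat tori form a natural class of hyperbolic surfaces, depending on two arbitrary functions of one variable.

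\subsection{Round fronts and main result}

\begin{Definition}\label{round}
A front is \emph{round} if $I$ is the image of a segment $[\alpha,\beta]\subset\R$ with $\beta-\alpha<\pi$, and there is a point $O\in S^2$ such that
\begin{enumerate}\itemsep=0pt
\item[a)] $\langle O,\gamma^r(s)\rangle>0$ for all $s\in S^1$ and $r\in[\alpha,\beta]$;
\item[b)] the curve $\tau$, which by a) avoids $\pm O$, has winding number $\pm1$ about the axis $\R O$.
\end{enumerate}
\end{Definition}

Condition a) is a form of the notion of a condensed curve from \cite{SZ}. Every convex curve of non-zero curvature is round, see Lemma~\ref{convex}.

For a round front, $C$ is a non-empty closed subset of $I$, see Lemma~\ref{support}. We call the smallest subarc $W\subset I$ containing $C$ the \emph{width interval}. For a convex curve, its ends are the half-lengths of the shortest and the longest double normals.

\begin{Theorem}\label{main}
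The map $\Phi$ of an admissible pair $(A_1,A_2)$ is an embedding if and only if, after a possible interchange of $A_1$ and $A_2$,
\begin{enumerate}\itemsep=0pt
\item[$1)$] the front $A_2$ is round, and
\item[$2)$] the equidistants $\gamma_1^r$ are simple for the two ends $r$ of its width interval $W_2$.
\end{enumerate}
The flat tori embedded in $S^3$ are exactly the preimages of the surfaces $\Phi(S^1\times S^1)$ for these pairs.
\end{Theorem}

\begin{Theorem}\label{conn}
Any flat torus embedded in $S^3$ can be joined to the Clifford torus by a smooth isotopy consisting of embedded flat tori. Likewise, any closed connected flat surface embedded in $\R P^3$ can be deformed to a quadric through embedded flat, and hence hyperbolic, surfaces.
\end{Theorem}

\begin{Example}
Let $A_2$ be a convex curve of constant width $2c$, so that $W_2=\{c\}$. Take any simple curve as $\gamma_1^c$, subject only to the curvature bound $I_1\cap I_2=\varnothing$. The resulting torus is embedded, however closely distant arcs of this curve approach one another.
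\end{Example}

Part ``if'' of Theorem~\ref{main} is proved in Section~\ref{suff}, and part ``only if'' in Section~\ref{nec}. Theorem~\ref{conn} and the last assertion of Theorem~\ref{main} are deduced in Section~\ref{end}. Arnold's conjecture for non-flat hyperbolic surfaces is not settled here.

\section{Topological reformulations}

\subsection{Self-intersections and chords}

\begin{Lemma}\label{prim}
Any closed connected flat surface $M$ embedded in $\SO(3)$ is the image of an injective map $\Phi$ defined by an admissible pair.
\end{Lemma}

\begin{proof}
A one-sided closed surface in $\R P^3$ is dual to the generator $w$ of $H^1(\R P^3;{\mathbb Z}_2)$, so its Euler characteristic is $w^3=1$ modulo $2$. Therefore $M$ is a two-sided torus. By Theorem~\ref{kit}, its universal covering is a map $\Phi\colon\R^2\to M$ of the above form. Normalize the parameters so that $\lambda_1=\lambda_2=1$. We must show that any deck transformation $\sigma\neq{\rm id}$ is a translation by periods of $A_1$ and $A_2$.

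It preserves $\Phi$ and the normal $\nu=A_1\hat e_3A_2^{-1}$, and hence also the maps $\nu\Phi^{-1}=\hat\tau_1(s)$ and $\Phi^{-1}\nu=\hat\tau_2(t)$. Since $\tau_i'\ne0$, we get $\sigma(s,t)=(\sigma_1(s),\sigma_2(t))$. Then $A_i\circ\sigma_i=A_ig$ for one constant rotation $g$ fixing $e_3$. Differentiation gives
\[
\sigma_i'\cdot u(\rho_i\circ\sigma_i)=g^{-1}u(\rho_i),
\]
so $\sigma_i'=\pm1$. As $\sigma$ preserves the orientation and has no fixed points, both signs are positive. Thus $g$ preserves the set of values of $u(\rho_1)$, which is an arc shorter than $\pi$. Hence $g=1$.
\end{proof}

A \emph{chord} of a front $A$ is a rotation $A(s)^{-1}A(s')$ with $s\neq s'$. Let $D$ be the set of chords. It is invariant under inversion, and $D\cup\{1\}$ is compact. Clearly
\begin{equation}\label{double}
\Phi(s,t)=\Phi(s',t')\iff A_1(s)^{-1}A_1(s')=A_2(t)^{-1}A_2(t').
\end{equation}
So $\Phi$ is injective if and only if both $A_i$ are injective and $D_1\cap D_2=\varnothing$. (In terms of double tangencies of two curves, this relation is used in~\cite{KU}.)

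Let $g$ be the common value on the right of \eqref{double}. By \eqref{dphi}, \emph{the two sheets of $\Phi$ are tangent exactly when $ge_3=\pm e_3$.} The rotations with $ge_3=-e_3$ are the half-turns $h_r$ about the axes $u(r)$, and $h_r\in D$ means that $r\in C$.

\subsection{Linking numbers and double points of equidistants}

\begin{Lemma}\label{collar}
If a segment $[r_1,r_2]$ is disjoint from $I$ and its ends belong to $J$, then $(s,r)\mapsto\gamma^r(s)$ is an embedding of $S^1\times[r_1,r_2]$. In particular, $[r_1,r_2]\subset J$.
\end{Lemma}

\begin{proof}
By \eqref{der} the map is an immersion. Each boundary curve divides $S^2$ into two discs, and near this curve the annulus lies on the side of one of them. Glue the other disc to the annulus along the curve. We obtain a local homeomorphism $S^2\to S^2$, which must be a homeomorphism.
\end{proof}

We call such an annulus a \emph{collar}. The function $r$ has unit gradient on it, so any path joining its boundary curves has length at least $r_2-r_1$. By the lemma, condition 2) of Theorem~\ref{main} is equivalent to $W_2\subset J_1$.

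The \emph{angle} of a double point $\gamma^r(s)=\gamma^r(s')$, $s\ne s'$, is the angle $\varphi\in[0,\pi]$ between $\tau(s)$ and $\tau(s')$. Such a point exists if and only if $\exp(\varphi\hat u(r))\in D$. If $A$ is injective, then $\varphi>0$.

\begin{Proposition}\label{angle}
Suppose that $\Phi$ is an embedding and $r\notin I_1$. If $\gamma_2^r$ has a double point of angle $\varphi$, then $\gamma_1^r$ has no double points of angles $\le\varphi$.
\end{Proposition}

\begin{proof}
For $g\notin D_1\cup\{1\}$ the oriented curves $A_1$ and $A_1g$ are disjoint. Let $L(g)$ be the linking number of their full preimages in $S^3$. It is a locally constant function of $g$. Put $g_\chi=\exp(\chi\hat u(r))$.

First we show that $L(g_\varphi)=L(g_\varepsilon)$ for small $\varepsilon>0$. Since $A_1$ is injective, its chords close to $1$ have $s'$ close to $s$. The directions of their logarithms are therefore close to the set $\{\pm u(\rho)\colon\rho\in I_1\}$. This set consists of two disjoint arcs in $S^2$, and the complement of a thin neighbourhood of it is connected. The exponential of a small punctured cone over this complement is a connected set $N$ which misses $D_1\cup\{1\}$ and contains $g_\varepsilon$ for all small $\varepsilon>0$.

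Now write $g_\varphi=A_2(t)^{-1}A_2(t')$. The path $A_2(t)^{-1}A_2(t'')$, $t<t''\le t'$, lies in $D_2$, so it misses $D_1\cup\{1\}$. It leaves $1$ in the direction $\pm u(\rho_2(t))$, where $\rho_2(t)\notin I_1$. Hence it starts in $N$, if the neighbourhood above is thin enough. The equality follows.

On the other hand, $L(g_\varphi)-L(g_\varepsilon)$ is, up to sign, twice the intersection number of $A_1$ with the cylinder $A_1(s)g_\chi$, $\varepsilon\le\chi\le\varphi$. The intersections $A_1(s')=A_1(s)g_\chi$ correspond to the double points of $\gamma_1^r$ of angles $\chi\le\varphi$. Here $\chi<\varphi\le\pi$, because $g_\varphi\notin D_1$. In the left trivialization of the tangent bundle, the sign of such a point is that of
\begin{multline*}
\det\big(u(r),\ \lambda_1(s)\,g_\chi^{-1}u(\rho_1(s)),\ \lambda_1(s')\,u(\rho_1(s'))\big)\\
=\lambda_1(s)\sin(\rho_1(s)-r)\cdot\lambda_1(s')\sin(\rho_1(s')-r)\cdot\sin\chi .
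\end{multline*}
This is positive, since the continuous function $\lambda_1\sin(\rho_1-r)$ has no zeros. So all intersections are transversal and have the same sign. Their total is zero, hence there are none.
\end{proof}

\begin{Remark}
Linking numbers of asymptotic curves were already applied to embedded flat tori in~\cite{Ki95}. For $\varphi=\pi$, the last computation is a form of Arnold's relation between the invariants $J^\pm$ and the number of double points~\cite{Ar94}.
\end{Remark}

\begin{Corollary}\label{cover}
If $\Phi$ is an embedding, then
\begin{enumerate}\itemsep=0pt
\item[$a)$] every level outside $I_1\cup I_2$ belongs to $J_1\cup J_2$;
\item[$b)$] $C_2\setminus I_1\subset J_1$ and $C_1\setminus I_2\subset J_2$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Interchanging the fronts replaces $\Phi(s,t)$ by its inverse, so Proposition~\ref{angle} applies in both orders. In a), if both equidistants had double points, then each of their angles would be greater than the other. Statement b) is the case $\varphi=\pi$.
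\end{proof}

\subsection{Support functions}

Fix $O\in S^2$. On the set of frames $A$ with $Ae_3\neq\pm O$ introduce Euler angles $\theta,\psi,x$. Here $\theta$ and $\psi\in(-\pi/2,\pi/2)$ are the longitude and latitude of $\tau=Ae_3$ with respect to the pole $O$, and
\[
A^{-1}O=u(x)\cos\psi+e_3\sin\psi,\qquad\text{so that}\qquad \langle O,\gamma^r\rangle=\cos\psi\,\cos(r-x).
\]
Along a tangent vector $A\hat\Omega$ with $\Omega=\lambda u(\rho)$, differentiation of $Ae_3$ and $A^{-1}O$ gives
\begin{equation}\label{theta}
d\theta=\lambda\,\frac{\cos(\rho-x)}{\cos\psi},\qquad dx=\sin\psi\,d\theta .
\end{equation}
For $\Omega=e_3$ we have $d\theta=0$ and $dx=-1$. Thus for an arbitrary $\Omega$
\begin{equation}\label{contact}
\langle \Omega,e_3\rangle=\sin\psi\,d\theta-dx .
\end{equation}

Suppose that a front has a continuous real-valued radius $\rho$, and that
\begin{equation}\label{star}
\langle O,\gamma^{\rho(s)}(s)\rangle>0\ \text{ for all } s,\qquad \tau\text{ has winding number $\pm1$ about }\R O .
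\end{equation}
This is true for round fronts. By \eqref{theta}, we can take $\theta\in\R/2\pi{\mathbb Z}$ as the parameter, and then $\lambda>0$. Choose the branch $x(\theta)$ with $|x-\rho|<\pi/2$ and put
\[
w(\theta)=\tfrac12\big(x(\theta)+x(\theta+\pi)\big).
\]

\begin{Lemma}\label{support}
Under condition \eqref{star}, the curve $\tau$ is injective, and $C$ is the set of critical values of $w$ modulo $\pi$. If the front is round, then
\[
\alpha\le w\le\beta,\qquad \beta-\pi/2<w<\alpha+\pi/2 .
\]
In particular, $W=[\min w,\max w]$.
\end{Lemma}

\begin{proof}
The curve $\tau$ is injective because it is parameterized by its longitude. The equality $\tau(\theta')=-\tau(\theta)$ means that $\theta'=\theta+\pi$ and $\psi(\theta+\pi)=-\psi(\theta)$. By \eqref{theta}, the latter condition is $w'(\theta)=0$. In this case $A(\theta+\pi)=A(\theta)h_r$ for some $r$. Applying the inverses of both sides to $O$, we get $x(\theta+\pi)\equiv2r-x(\theta)$ modulo $2\pi$. So $r=w(\theta)$ in $\T$.

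For a round front, $|x-c|<\pi/2$ for all $c\in[\alpha,\beta]$, which gives the strict inequalities. Let $m=O\times\tau(\theta)/\cos\psi(\theta)$. Then
\[
\langle m,\gamma^c(\theta)\rangle=\sin(x(\theta)-c),\qquad \langle m,\gamma^c(\theta+\pi)\rangle=-\sin(x(\theta+\pi)-c).
\]
By \eqref{der},
\[
\sin(x(\theta)-c)+\sin(x(\theta+\pi)-c)=\int_\theta^{\theta+\pi}\lambda\,\sin(\rho-c)\cos\psi\,\sin(\theta'-\theta)\,d\theta' .
\]
The integral is non-negative for $c=\alpha$ and non-positive for $c=\beta$. Hence $\alpha\le w\le\beta$.
\end{proof}

\section{Proof of part ``if'' of Theorem \ref{main}}\label{suff}

\subsection{Contraction of a round front}

We use a M\"obius contraction towards the centre of a hemisphere. N.~Saldanha and P.~Z\"uhlke~\cite{SZ} applied such contractions to curves with constrained curvature. Here the double normals must also be controlled.

\begin{Proposition}\label{contr}
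Let $A$ be a round front, with levels shifted so that $\min w\le0\le\max w$. There is a smooth family of fronts $A^{(\varepsilon)}$, $0\le\varepsilon\le1$, such that $A^{(1)}=A$, $A^{(0)}$ is a point front, and for all $\varepsilon$
\[
I^{(\varepsilon)}\subset I,\qquad C^{(\varepsilon)}\subset W,\qquad \tau^{(\varepsilon)}\text{ is injective}.
\]
\end{Proposition}

\begin{proof}
By Lemma~\ref{support}, $-\pi/2<\alpha\le0\le\beta<\pi/2$. Consider the flow of the vector field $O-\langle O,z\rangle z$ on $S^2$. In the stereographic chart from $-O$, its time $v$ map is multiplication by $\varepsilon=e^{-v}$. Being conformal, this map acts on the frames. Let $A^{(\varepsilon)}$ be the image of $A$. It is a front, and its curve $\gamma^0$ stays in the open hemisphere centred at $O$.

\emph{Curvature.} At each point, $A$ is tangent in $\SO(3)$ to the front of its osculating circle, which may have radius $0$. The flow takes circles to circles and preserves this tangency. Consider a circle of radius $R<\pi/2$ whose centre is at distance $\delta<\pi/2$ from $O$. The ends of its diameter lying on a meridian have coordinates $\delta\pm R$ and move with velocities $-\sin(\delta\pm R)$. So
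\[
\frac{d\delta}{dv}=-\sin\delta\,\cos R,\qquad \frac{dR}{dv}=-\cos\delta\,\sin R,
\]
and neither $\delta$ nor $R$ increases. The sign of $\rho$ is preserved as well. Therefore $I^{(\varepsilon)}\subset I$, and condition \eqref{star} holds for all $\varepsilon>0$.

\emph{The limit.} In the chart, the base point of a frame is multiplied by $\varepsilon$ and the direction of its normal is unchanged. So the family extends smoothly to $\varepsilon=0$. This direction rotates with non-zero speed along the front, because no osculating circle passes through $-O$. Hence $A^{(0)}$ is a front with $\gamma^0\equiv O$. By continuity it makes one turn.

\emph{Double normals.} Let $x(v,\theta)$ be the support function of $A^{(\varepsilon)}$. We have $|x|<\pi/2$, since $\langle O,\gamma^0\rangle>0$ and $|\rho|<\pi/2$. For the derivative of the frame in $v$ at fixed $\theta$, the left side of \eqref{contact} is the normal velocity of $\gamma^0$. This velocity equals $\langle O,\gamma^{\pi/2}\rangle=\cos\psi\sin x$. Thus
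\[
\partial x/\partial v=-\cos\psi\,\sin x .
\]
At a critical point of $w(v,\cdot)$, the values of $\cos\psi$ at $\theta$ and $\theta+\pi$ coincide. There
\[
\partial w/\partial v=-\tfrac12\cos\psi\,\big(\sin x(\theta)+\sin x(\theta+\pi)\big),
\]
which has the sign opposite to that of $w$. So $\max w$ cannot increase while it is positive, and $\min w$ cannot decrease while it is negative. The values of $w$ therefore stay in $W$, and Lemma~\ref{support} completes the proof.
\end{proof}

\subsection{Absence of self-tangencies}\label{notang}

Let $A_2$ be round and $W_2\subset J_1$. Shift the levels of both fronts so that $0\in W_2$, and deform $A_2$ as in Proposition~\ref{contr}. All pairs $(A_1,A_2^{(\varepsilon)})$ are admissible, so we obtain a smooth family of flat immersions $\Phi_\varepsilon$.

None of them has a self-tangency. Indeed, suppose that \eqref{double} holds with a common value $g$ such that $ge_3=\pm e_3$.
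\begin{itemize}\itemsep=0pt
\item If $ge_3=e_3$, then $t=t'$ by the injectivity of $\tau_2^{(\varepsilon)}$. Hence $g=1$, and $s=s'$ because $\gamma_1^0$ is simple.
\item If $g=h_r$, then $r\in C_1$ and $r\in C_2^{(\varepsilon)}\subset W_2\subset J_1$, which is impossible.
\end{itemize}

Transversal self-intersections persist under small perturbations, and so do embeddings. The set of $\varepsilon$ for which $\Phi_\varepsilon$ is an embedding is thus open and closed in $[0,1]$. It contains $0$ by Example~\ref{hopf}. Hence \emph{all $\Phi_\varepsilon$ are embeddings}, including $\Phi_1=\Phi$. \qed

\section{Proof of part ``only if'' of Theorem \ref{main}}\label{nec}

The main task is to show that one of the two fronts is round. This is done by means of three statements about a single front.

\subsection{Fronts with a convex equidistant}

\begin{Lemma}\label{convex}
If $J\not\subset I+\pi/2$, then the front is round.
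\end{Lemma}

\begin{proof}
After a shift and possibly a reversal of levels, $\gamma^0$ is simple and $0<\rho<\pi/2$. A simple closed spherical curve of non-zero geodesic curvature bounds a convex domain $K$ in an open hemisphere (see, e.g., \cite{Li}). The inner normals $\gamma^{\pi/2}(s)$ lie in the dual domain
\[
K^*=\{y\colon\langle y,z\rangle\ge0\text{ for all }z\in K\}.
\]
The interiors of $K$ and $K^*$ have a common point $O$. Otherwise some unit vector $y$ would be non-negative on $K$ and non-positive on $K^*$, although $y\in K^*$.

Then $\langle O,\gamma^r\rangle>0$ for $r=0$ and $r=\pi/2$, hence for all intermediate $r$. Since $\langle O,\gamma^{\pi/2}\rangle\ne0$, the projections of $\gamma^0$ and $\tau$ to $O^\perp$ are linearly independent. So $\tau$, like $\gamma^0$, winds once about $\R O$.
\end{proof}

\subsection{Simple equidistants of the remaining fronts}

\begin{Proposition}\label{narrow}
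Suppose that $I=[0,d]$ with $d<\pi/2$, and $J\subset[\pi/2,\pi/2+d]$. Then every $r\in J$ satisfies $\pi-d<r<2d$.
\end{Proposition}

\begin{proof}
As $J$ is open, it suffices to prove the non-strict inequalities. Suppose they fail for some $r\in J$. Then the greater of the numbers $\pi-r$ and $r-d$ exceeds $d$. Reversing the levels if necessary, we may assume that it is $r-d$. Choose $a$ slightly less than $\pi-r$ and $b$ slightly less than $r-d$, so that
\[
0<a\le b<\pi/2,\qquad a+b>\pi/2,\qquad a+2b>\pi,\qquad r-b<\pi/2 .
\]
Put $\Gamma=\gamma^r$. Let $U$ be the component of $S^2\setminus\Gamma$ on the side of decreasing levels, and $U'$ the other one. The segment $[r-b,r+a]$ is disjoint from $I$. So the focal distances of $\Gamma$ exceed $b$ on the side of $U$ and exceed $a$ on both sides. Define
\[
X=\{q\in U\colon\dist(q,\Gamma)\ge b\}.
\]

\emph{Step 1. If an open disc in $U$ of radius less than $b$ touches $\Gamma$ at two points, then both parts into which its radii to these points divide $U$ contain points of $X$.}

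This is the argument behind the Pestov--Ionin theorem~\cite{PI}. Take the midpoint of the arc of $\Gamma$ bounding one part, and inflate a disc in $U$ tangent to $\Gamma$ at this point. Shortest paths to $\Gamma$ with different endpoints can meet only at a common initial point. So, if the radius reaches $b$, then the centre is a point of $X$ in our part.

Otherwise the disc acquires a second point of contact, since its radius is less than the focal distance. For the same reason as above, this point can be taken on our closed arc. We obtain a similar configuration, with a smaller part and an arc at most half as long. The process cannot continue forever. Indeed, the map $(s,j)\mapsto\gamma^{r-j}(s)$, $0\le j\le b$, is an immersion, and so is injective over sufficiently short arcs.

The same inflation shows that $U'$ contains an open disc of radius $a$. Denote its centre by $y$.

\emph{Step 2. The set $X$ is connected.}

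As $X$ is closed, it suffices to show that it contains the midpoint $m$ of any two of its points $q\ne q'$. Both are at distance at least $a+b$ from $y$, so
\[
\dist(q,q')\le2(\pi-a-b)<2b .
\]
The open discs of radius $b$ centred at $q,q'$ therefore overlap, and $m\in U$. The complement of their union is a circular digon containing $\Gamma$. Its angles are less than $\pi$, so $\Gamma$ avoids its vertices.

Consider the closed discs inscribed in the digon. Their centres run along the perpendicular bisector of $q,q'$ from one vertex to the other, and their radii first increase and then decrease. Thus the discs of radius greater than $a$ form an interval in this family. Stereographic projection from one vertex turns the digon into a plane angle and the family into a homothetic one. We see that the discs containing a given point $z\in\Gamma$ form a segment $[k_-(z),k_+(z)]$ of the family, depending continuously on $z$.

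Let $z_0$ minimize $k_+$ on $\Gamma$. It lies on that boundary arc of the disc $k_+(z_0)$ which faces the vertex of the angle, and $\Gamma$ does not enter the region between the vertex and this arc. Hence $\Gamma$ is tangent to this disc at $z_0$, and at least one of its half-branches at $z_0$ stays in the disc. The spherical radius of this disc is therefore greater than $a$. The same holds for the disc $\max k_-$. It follows that every segment $[k_-(z),k_+(z)]$ meets the interval of discs of radius greater than $a$.

So any $z\in\Gamma$ lies in an inscribed disc of some radius $R>a$. Its centre is at distance $b+R>\pi/2$ from $q$ and $q'$, hence at distance at least $b+R$ from $m$. Consequently $\dist(z,m)\ge b$, and $m\in X$.

\emph{Step 3.} Since $r-b<\pi/2$, there is a least $j\in(0,b)$ with $r-j\notin J$. By Lemma~\ref{collar} and continuity, all points of $\gamma^{r-j}$ lie in $U$ at distance $j$ from $\Gamma$. A double point of this curve is the centre of a disc as in Step~1. Its two radii miss $X$ and separate two points of $X$. This contradicts Step~2.
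\end{proof}

\subsection{Fronts with a wide collar}

We use Fenchel's refinement of Carath\'eodory's theorem~\cite{Fe}: any point of the convex hull of a compact connected set in $\R^n$ is a convex combination of at most $n$ points of this set.

\begin{Proposition}\label{wide}
Suppose that $[0,d]\subset J$ with $0\le d<\pi/2$, and that every element of $C$ has a representative $r$ with $\pi-d<r<2d$. Then the front is round.
\end{Proposition}

\begin{proof}
The sphere consists of the collar of levels $[0,d]$ and two closed topological discs: $P$, bounded by $\gamma^d$, and $Q$, bounded by $\gamma^0$. We have $\dist(P,Q)\ge d$. The reversal $r\mapsto d-r$ preserves the hypotheses and interchanges $P$ and $Q$. So Steps 1--3 apply to $Q$ as well.

\emph{Step 1. $P$ contains no antipodal points.}

Let $P'\supset P$ be the disc bounded by $\gamma^{r_0}$, where $r_0$ is slightly less than $d$. Consider a pair $(p,p')\in P'\times P'$ at distance $\ell\in(0,\pi)$. This distance can be decreased to first order within $P'\times P'$, unless both points are on the boundary and the shortest arc leaves both along the outer normals. In that case $\pi+r_0-\ell/2\in C$. But this number lies in $(2d,\pi+d)$, contrary to the hypothesis.

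By a partition of unity, for any small $\eta>0$ there is a vector field on the set $\{\eta\le\dist\le\pi-\eta\}$ which decreases the distance and points into $P'\times P'$ along its boundary. So any loop of non-antipodal pairs in $P'$ is homotopic, through such loops, to a loop of arbitrarily close pairs.

The shortest arcs joining the pairs of a loop define a map of an annulus to $S^2$, whose boundary goes to $P'$. Its degree over $S^2\setminus P'$ is a homotopy invariant and vanishes for close pairs. Now suppose that $p,-p\in P$. Consider the loop $(p,p')$, where $p'$ runs over a small circle around $-p$. Its degree is $\pm1$, a contradiction.

\emph{Step 2. The diameter of $P$ is less than $2d$, and $d>\pi/3$.}

The diameter $\ell<\pi$ is attained at two boundary points, and the shortest arc leaves both along the inner normals. Thus $d+\ell/2\in C$, so $\pi-d<d+\ell/2<2d$.

In particular, \emph{a shortest arc with ends in $P$ does not meet $Q$}, since all its points are at distance less than $d$ from $P$.

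\emph{Step 3. $P$ lies in an open hemisphere.}

Otherwise $0$ is a convex combination of three points $p_1,p_2,p_3\in P$, with positive coefficients by Step~1. These points divide a great circle $E$ into three shortest arcs, and $-p_i$ lies on the arc opposite to $p_i$. By Step~2, $-p_i\notin Q$ and $\dist(-p_i,P)>\pi-2d$. Hence $-p_i$ lies in the collar at a level less than $3d-\pi$. So there is a point $q_i\in Q$ with $\dist(-p_i,q_i)<3d-\pi<d$.

The open disc of radius $d$ centred at $q_i$ misses $P$. It meets $E$ in an arc containing $-p_i$, whose half-length $\omega$ satisfies
\[
\cos\omega=\frac{\cos d}{\cos\dist(q_i,E)}\le\frac{\cos d}{\cos(3d-\pi)}=\frac1{3-4\cos^2d}<\frac12 .
\]
Thus each of the three arcs of $E$ is longer than $2\pi/3$, which is absurd.

\emph{Step 4. The spherical convex hulls $\widehat P$ and $\widehat Q$ are disjoint.}

By Fenchel's theorem in a gnomonic chart, $\widehat P$ is the union of the shortest arcs with ends in $P$, and similarly for $\widehat Q$. By Step~2, $\widehat P\cap Q=\widehat Q\cap P=\varnothing$.

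Suppose that a shortest arc with ends in $Q$ meets $\widehat P$. Its ends are outside $\widehat P$, so it contains the whole intersection of its great circle with $\widehat P$. Since $P$ is connected, a great circle meeting $\widehat P$ also meets $P$. Thus $\widehat Q$ meets $P$, a contradiction.

\emph{Step 5.} By Steps 3 and 4, $0$ is not in the convex hull of $P\cup(-Q)$. Choose $O$ such that $\langle O,\cdot\rangle$ is positive on $P$ and negative on $Q$. Then $\langle O,\gamma^r\rangle>0$ for $r=d$ and $r=\pi$, hence on the segment $[d,\pi]$, which contains $I$. This is condition a) of Definition~\ref{round}.

The equator $S^2\cap O^\perp$ lies in the collar, and each normal segment $\{\gamma^r(s)\colon0\le r\le d\}$ crosses it exactly once. The crossing point thus defines a homeomorphism of $S^1$ onto the equator. This point is orthogonal to $\tau(s)$, so $\tau$ winds once about $\R O$. This is condition b).
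\end{proof}

\subsection{End of the proofs}\label{end}

Suppose that $\Phi$ is an embedding. The arcs $I_1,I_2$ are disjoint in a circle of length $\pi$, so we may assume that $I_2=[0,d]$ with $d<\pi/2$.

If $J_2\not\subset I_2+\pi/2$, then $A_2$ is round by Lemma~\ref{convex}.

Otherwise, for small $\eta>0$ the levels $-\eta$ and $d+\eta$ lie outside $I_1\cup I_2\cup J_2$. By Corollary~\ref{cover}\,a) they belong to $J_1$, and by Lemma~\ref{collar}, $[0,d]\subset J_1$. Hence $C_1$ misses $I_2$, and Corollary~\ref{cover}\,b) gives $C_1\subset J_2$. By Proposition~\ref{narrow}, the front $A_1$ satisfies the hypotheses of Proposition~\ref{wide}, so it is round.

In both cases, renumber the fronts so that $A_2$ is round. The ends of $W_2$ belong to $C_2\cap I_2\subset C_2\setminus I_1$, hence to $J_1$. This proves the criterion of Theorem~\ref{main}.

Now take any pair satisfying the criterion. Section~\ref{notang} joins its torus, through embedded flat tori in $\SO(3)$, to a torus of Example~\ref{hopf} over a simple closed curve. An isotopy of this curve to a great circle continues the deformation to the image of a Clifford torus, which is a quadric. The whole isotopy lifts to $S^3$. In particular, the preimage of the initial surface is connected, and so is an embedded flat torus.

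Conversely, by Lemma~\ref{prim} every closed connected flat surface embedded in $\R P^3$ comes from such a pair. By Statement~2 of Theorem~\ref{kit}, every flat torus embedded in $S^3$ is the preimage of such a surface. Finally, all Clifford tori form one orbit of the connected group $\SO(4)$. Theorems~\ref{main} and~\ref{conn} are proved. \qed

\end{document}
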